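\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ep}{\epsilon}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{Stability for the elliptic Cauchy problem\\ with Sobolev coefficients in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Cauchy problem for $\dv(A\nabla u)+cu$ in dimension three. We prove H\"older stability in the interior and global logarithmic stability when the Lipschitz condition on the matrix $A$ is replaced by $\nabla A\in L^3$. In particular, $A$ may be discontinuous.

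More generally, it suffices that $\nabla A$ be locally small in a scale invariant Morrey norm of exponent $p>2$. The threshold $2$ is sharp: for $p<2$ even uniqueness fails.
\end{abstract}

\section{Introduction}

Hadamard's example shows that the solution of an elliptic equation depends continuously on its Cauchy data only in presence of an a-priori bound. Even then, the rate is at best of H\"older type in the interior and of logarithmic type up to the boundary. Alessandrini, Rondi, Rosset and Vessella \cite{ARRV} obtained both rates for the operator $\dv(A\nabla\,\cdot)+c$, in Lipschitz domains and with data in the natural trace spaces. In dimension $n\ge3$ they require that $A$ be Lipschitz continuous.

This assumption cannot be relaxed in the scale of H\"older spaces. Our purpose is to show that in dimension three it can be relaxed a great deal in terms of the integrability of $\nabla A$, with no loss in the type of stability, and to find the threshold in the scale of Morrey spaces.

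\subsection{Unique continuation and the regularity of the coefficients}

In the plane, complex analytic methods give stability for bounded measurable $A$, see \cite[Section~3]{ARRV}. For $n\ge3$, unique continuation holds when $A$ is Lipschitz, by Aronszajn, Krzywicki and Szarski \cite{AKS}. It may fail when $A$ is H\"older continuous, by Pli\'s \cite{Pl} and Miller \cite{Mi}. The borderline modulus of continuity is described by Osgood's condition, see Tarama \cite{Ta} and Mandache \cite{Ma}. Jeznach \cite{Je} proved strong unique continuation for log-Lipschitz matrices. He also showed that H\"older continuity can be enough for \emph{scalar} coefficients; the exponent $1/2$ is treated in \cite{half}.

For the lower order terms, scale invariant integrability conditions are known to be sufficient. Wolff \cite{Wo} allowed first order coefficients in $L^n$, and Koch and Tataru \cite{KT} obtained strong unique continuation under closely related conditions. These results still require pointwise bounds on $\nabla A$. None of the results above applies to a general matrix with $\nabla A\in L^q$, $q<\infty$.

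\subsection{The scheme of the proof}

By the method of \cite{ARRV}, stability follows from a three-spheres inequality. We prove the latter by a descent argument.

\begin{enumerate}[I)]
\item If the inequality fails then, in suitable coordinates, $e^{k\cdot x}u$ is exponentially concentrated in a small region. We call such a configuration a \emph{well}.
\item Every deep well contains a less deep one, on which $\nabla A$ is still relatively small. The new well may be a thin plate.
\item On a thin plate, only the conformal structure induced on its plane has to be accurately flat. This is achieved by approximately isothermal coordinates.
\item Wells of bounded depth are excluded by a perturbation argument.
\end{enumerate}

The idea of choosing the weight according to the solution, so as to obtain many disjoint regions of concentration, is due to Wolff \cite{Wo}. We combine it with the $2$-convex functions of Trudinger and Wang \cite{TW}, and this is what leads to the exponent $2$.

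\subsection{The main hypotheses and statements}

Given an exponent $p$, we write $\av{b}_D=(|D|^{-1}\int_D|b|^p)^{1/p}$, and we omit $D$ when it is understood. Let $A$ be a real symmetric matrix with entries in $W^{1,p}_{loc}(\R^3)$, and let $c$ be a real function. We assume
\begin{equation}\label{ell}
K^{-1}I\le A\le KI,\qquad |c|\le\kappa\rho_0^{-2},
\end{equation}
and, for some $r_*>0$,
\begin{equation}\label{morrey}
r\av{\nabla A}_{B_r(x)}\le\ep_*\qquad\text{for every }x\in\R^3,\ 0<r\le r_*.
\end{equation}
In the next three theorems $p>2$ is arbitrary, and $\ep_*>0$ is a sufficiently small number, only depending on $K$ and $p$.

By H\"older's inequality, \eqref{morrey} holds for some $r_*$ whenever $\nabla A\in L^3(\R^3)$. If $\nabla A\in L^q$ with $q>3$, then $r_*$ only depends on $K$, $q$ and $\|\nabla A\|_{L^q}$. The hypothesis of \cite{ARRV} is the case $q=\infty$.

We use the geometric definitions of \cite[Section~1.7]{ARRV}, and its normalization of norms by the length $\rho_0$. Let $\Omega\subset\R^3$ be a bounded connected open set. Let $\Sigma$ be an open Lipschitz portion of $\partial\Omega$, with constants $\rho_0,M_0$, having size at least $\rho_1$ at the point $P$. Let $u\in H^1(\Omega)$ satisfy $u|_\Sigma=g$ and
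\begin{equation}\label{cauchy}
\int_\Omega(A\nabla u\cdot\nabla\varphi-cu\varphi)=\int_\Sigma\psi\varphi-\int_\Omega(f\varphi-F\cdot\nabla\varphi)
\end{equation}
for all $\varphi\in H^1(\Omega)$ with compact support in $\Omega\cup\Sigma$, where
\[
\|g\|_{H^{1/2}(\Sigma)}+\rho_0\|\psi\|_{H^{-1/2}(\Sigma)}+\rho_0^2\|f\|_{L^2}+\rho_0\|F\|_{L^2}\le\eta .
\]
We call $K,p,\kappa,M_0,\rho_0/\rho_1,\rho_0/r_*$ the \emph{a-priori data}.

\begin{theorem}[Stability in the interior]\label{T1}
Assume \eqref{ell}--\eqref{cauchy} and $\|u\|_{L^2(\Omega)}\le E$. There are $C>0$ and $\alpha\in(0,1)$, only depending on the a-priori data, with the following property. If $0<h\le\rho_0/C$ and $G\subset\Omega$ is a connected open set with $\operatorname{dist}(G,\partial\Omega)\ge h$ and $\operatorname{dist}(P,G)<\rho_1/(8M_0)$, then
\[
\|u\|_{L^2(G)}\le C\Big(\frac{|\Omega|}{h^3}\Big)^{1/2}\eta^\delta(E+\eta)^{1-\delta},\qquad \delta=\alpha^{C|\Omega|/h^3}.
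\]
\end{theorem}

\begin{theorem}[Global stability]\label{T2}
Assume \eqref{ell}--\eqref{cauchy}, let $\partial\Omega$ be of Lipschitz class with constants $\rho_0,M_0$, and let $\|u\|_{H^1(\Omega)}\le E$. Then
\[
\|u\|_{L^2(\Omega)}\le C(E+\eta)\Big(\log\frac{E+\eta}{\eta}\Big)^{-\mu},
\]
where $C,\mu>0$ only depend on the a-priori data and on $|\Omega|/\rho_0^3$.
\end{theorem}

\begin{theorem}[Three-spheres inequality]\label{T3}
Assume \eqref{ell} and \eqref{morrey}. Let $u\in H^1(B_R)$ solve $\dv(A\nabla u)+cu=f+\dv F$, with $\rho_0^2\|f\|_{L^2}+\rho_0\|F\|_{L^2}\le\eta$. Then, for $0<r_1<r_2<r_3\le R$,
\[
\|u\|_{L^2(B_{r_2})}\le C\big(\|u\|_{L^2(B_{r_1})}+\eta\big)^\alpha\big(\|u\|_{L^2(B_{r_3})}+\eta\big)^{1-\alpha}.
\]
Here $C>0$ and $\alpha\in(0,1)$ only depend on $K$, $p$, $\kappa$, $\rho_0/r_*$, $\max\{R/\rho_0,1\}$, $r_2/r_1$ and $r_3/r_2$.
\end{theorem}

All three theorems are false for every $p<2$, however small $\ep_*$ is.

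\begin{theorem}[Sharpness of the exponent]\label{T4}
For every $K>1$ there exist a continuous symmetric matrix $A$ with $K^{-1}I\le A\le KI$, a bounded real function $c$ and a ball $B_R$ with the following properties. For every $1\le p<2$,
\[
r\av{\nabla A}_{B_r(x)}\le C_p\,r^{1/3}\qquad\text{for every }x\in\R^3,\ 0<r\le1 .
\]
Moreover, $\dv(A\nabla u)+cu=0$ has a real solution $u\in C^\infty(B_R)$, $u\not\equiv0$, which vanishes on a half ball.
\end{theorem}

\subsection{Concluding remarks}

\begin{enumerate}[1)]
\item For $n=3$, Theorems \ref{T1}, \ref{T2} and \ref{T3} extend Theorems 1.7, 1.9 and 1.10 of \cite{ARRV}. The types of the rates are optimal already for the Laplacian.
\item The isothermal coordinates are available because a plate in $\R^3$ is essentially two-dimensional. We make no claim for $n\ge4$.
\item We do not settle the endpoint $p=2$, nor the case of matrices in $W^{1,p}$, $2\le p<3$, which violate \eqref{morrey}.
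\end{enumerate}

Section~\ref{S2} contains a selection principle for measures, in which no differential equation appears. Wells are introduced in Section~\ref{S3}, and the descent is carried out in Section~\ref{S4}. Theorems \ref{T1}--\ref{T3} are proved in Section~\ref{S5}, and Theorem~\ref{T4} in Section~\ref{S6}.

\section{Concentration of measures on plates}\label{S2}

We write $x=(x',x_3)$ and $\nabla'=(\partial_1,\partial_2)$. A \emph{plate} of dimensions $r\ge d>0$ is a rigid copy of $Q(r,d)=\{|x'|<r,\ |x_3|<d\}$, and $\lambda Q$ denotes the concentric dilate of a plate $Q$. For $v\in\R^3$ let
\[
\cC_v(x)=|x|^2v-2(v\cdot x)x .
\]
The matrix $D\cC_v$ is the sum of a scalar matrix and a skew one. Given $k\ne0$, $\lambda\ge0$ and a unit vector $\omega$, the choice $v=-\lambda(k-2(k\cdot\omega)\omega)/|k|^2$ gives
\begin{equation}\label{mob}
k\cdot\cC_v(x)\le\lambda\big(|x|^2-2(x\cdot\omega)^2\big),\qquad |k||v|=\lambda .
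\end{equation}
Indeed, the quadratic form on the left is bounded in modulus by $\lambda|x|^2$ and equals $-\lambda$ at $\omega$, so that $\omega$ is an eigenvector.

\begin{proposition}[Selection of a plate]\label{sel}
Let $\delta>0$. There is $C=C(\delta)$, and for every large $M$ there is $C_M$, such that the following holds for $t_0\ge C_M$ and $h\ge C_Mt_0$. Let $Q=Q(r,d)$, $\theta=d/r$, $k\ne0$ and $0\le g\in L^1(Q)$. Let $m\neq0$ be a finite measure on $Q$ with $m(Q\setminus\frac12Q)\le e^{-h}m(Q)$.

Then there exist a plate $Q'$, with centre $x_0$ and dimensions $r'$ and $d'=\theta'r'$, a number $h'\in[t_0/C_M,h/2]$ and vectors $\xi_*,v$ such that:
\begin{enumerate}[\rm(a)]
\item $2Q'\subset Q$, and the measure $m'=e^{\xi_*\cdot x+k\cdot\cC_v(x-x_0)}m$ satisfies
\[
m'(2Q'\setminus\tfrac14Q')\le e^{-h'}m'(\tfrac14Q'),\qquad m'(\tfrac14Q')>0;
\]
\item $r'\le r/\sqrt M$ and $h'/d'\le C\max\{1,\theta\sqrt M\}\,h/d$;
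\item $C_M^{-1}\le\theta'/\theta\le C_M$, the axes of $Q$ and $Q'$ form an angle at most $C_M\theta$, $|\xi_*\cdot x|\le C_Mh$ on $Q$, and $|k||v|\le C_Mh'/r'^2$;
\item the number $J=\big(\frac{h'}{r'd'}\big)^2\big(\frac{h}{rd}\big)^{-2}$ lies in $[C_M^{-1},C_M]$, and the mean values of $g$ satisfy one of the alternatives
\begin{align*}
&{\rm(I)}\quad J\ge M/C\quad\text{and}\quad g_{2Q'}\le J^{1+\delta}g_Q,\\
&{\rm(II)}\quad h'\le t_0\quad\text{and}\quad g_{2Q'}\le C_M\,g_Q .
\end{align*}
\end{enumerate}
\end{proposition}

In the proof, the constants $c,C$ are independent of $M$. We may assume that $m(Q)=1$ and, by a dilation, that $r=\sqrt{hM}$. Put
\[
M'=\max\{1,M\theta^2\},\qquad\vartheta=\min\{1,\theta\sqrt M\},\qquad y=(x',x_3/\vartheta).
\]
Then $Q=\{|y'|<\sqrt{hM},\ |y_3|<\sqrt{hM'}\}$. Points, lengths and derivatives refer to the coordinates $y$, unless $x$ is mentioned. Let
\[
f(\xi)=-\log\int e^{-|\xi-y|^2/2}dm(y),\qquad q(y)=c_0\Big(\frac{|y'|^2}{M}+\frac{y_3^2}{M'}\Big),\qquad c_0=10^{-3}.
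\]
The function $L(\xi)=\frac12|\xi|^2-f(\xi)$ is convex, and $f\ge\frac12\operatorname{dist}(\cdot,Q)^2$. Hence
\begin{equation}\label{fq}
D^2f\le I,\qquad|\nabla f|^2\le2f,\qquad q\le6c_0h+4c_0f .
\end{equation}

For a symmetric matrix $S$, let $T(S)=(\operatorname{tr}S)I-S$ and $\sigma_2(S)=\frac12T(S):S$. A function $\psi$ is \emph{$2$-convex} if $D_x^2\psi$ belongs, in the sense of distributions, to the convex cone $\{\operatorname{tr}S\ge0,\ \sigma_2(S)\ge0\}$. On this cone $T(S)\ge0$, that is, the sum of any two eigenvalues is nonnegative. We recall from \cite[Section~2]{TW} that the maximum of two $2$-convex functions is $2$-convex. Moreover, for concentric balls in the coordinates $x$,
\begin{equation}\label{holder}
\operatorname{osc}_{B_\rho}\psi\le C(\rho/R)^{1/2}\operatorname{osc}_{B_R}\psi,\qquad\rho\le R .
\end{equation}

\begin{lemma}\label{contact}
There exist a $2$-convex function $\psi\le f-q$, with $-I\le D^2\psi\le I$ and $D^2_x\psi\ge-I$, and a bounded set $Z$ on which $\psi+q=f\le h/10$, such that
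\[
|Z|\ge\frac{c\,|Q|}{MM'\log M}.
\]
\end{lemma}

\begin{proof}
Let $\psi$ be the largest $2$-convex minorant of $\min\{f-q,\,2q+h/10\}$ on $\R^3$. By \eqref{fq}, $2q-h/10$ is a competitor. So is $\frac12(\psi(\cdot+w)+\psi(\cdot-w)-|w|^2)$ for every $w$, whence $D^2\psi\le I$. Thus the middle eigenvalue of $D^2_x\psi$ is at most $1$, and the least one is at least $-1$. This proves the bounds on the Hessian, and also $\sigma_2(D_x^2\psi)\le3\vartheta^{-2}$.

Almost everywhere off the contact set we have $\sigma_2(D^2_x\psi)=0$. Otherwise $\psi$ could be increased near a point of twice differentiability, by taking the maximum with a perturbation of its Taylor polynomial.

The function $V=(q+h/50-\psi)_+$ is bounded by $h$ and supported in $CQ$. Let $Z$ be the part of the contact set where $V>0$. On $Z$ we have $\psi=f-q$ and $f<2q+h/50$, so $f\le h/10$ by \eqref{fq}. The tensor $T$ of a Hessian is divergence free. Integrating by parts in $x$, we get
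\begin{align*}
3h\vartheta^{-2}\int_Zdx&\ge\int V\big(\sigma_2(D^2_x\psi)-\sigma_2(D_x^2q)\big)dx\\
&=\frac12\int T(D_x^2\psi+D_x^2q)\nabla_xV\cdot\nabla_xV\,dx\ge\frac{ch}{d^2}\int|\nabla'V|^2dx .
\end{align*}

At some point of $Q$ we have $f\le C\log(hM)\le h/100$, and there $V\ge h/100$. Now use \eqref{holder} with $R=d$ in the vertical direction, and the bound $|\nabla\psi|\le C\sqrt h$, valid in $2Q$, in the horizontal ones. We find that $V\ge h/200$ on a cylinder of radius $c\sqrt h$ and of $x_3$-height $cd$. On each horizontal plane which meets this cylinder, the Dirichlet integral of $V$ is at least $ch^2/\log M$. Hence $\int_Zdx\ge ch^2\vartheta^2/(d\log M)$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sel}]
\step{Step 1: a stopping rule.}
Let $L^+(\xi)=\max\{L(\xi),\frac12|\xi|^2-h\}$, and
\[
e(y,\xi)=L^+(\xi)-y\cdot\xi-\min_\eta\big(L^+(\eta)-y\cdot\eta\big),\qquad P(y,t)=\{\xi:e(y,\xi)\le t\}.
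\]
The set $P(y,t)$ is convex and has diameter at most $C\sqrt{h+t}$. For $\xi\in Z$, Lemma~\ref{contact} and \eqref{fq} give $L^+(\xi+\eta)\le L(\xi)+\nabla L(\xi)\cdot\eta+|\eta|^2$ for all $\eta$. Since $e\ge0$, it follows that
\begin{equation}\label{ball}
\xi\in Z\cap P(y,t)\quad\Longrightarrow\quad|y-\nabla L(\xi)|\le2\sqrt t,\quad B_{\sqrt t}(\xi)\subset P(y,4t).
\end{equation}

Let $\cK$ be the John ellipsoid of $P(y,t)$, translated to the origin. In the coordinates $x$, the linear form $\eta\cdot y$ has coefficients $(\eta',\eta_3/\vartheta)$. Denote the semiaxes of $\widehat\cK=\{(\eta',\eta_3/\vartheta):\eta\in\cK\}$ by
\[
\sqrt t\,\rho_1\le\sqrt t\,\rho_2\le\sqrt t\,\rho_3/\vartheta .
\]
Then $|P(y,t)|\approx t^{3/2}\rho_1\rho_2\rho_3$ and $\rho_j\le C\sqrt{1+h/t}$. Also, $\rho_j\ge c$ if $P(y,t)$ contains a ball of radius $c\sqrt t$. Up to a factor $3$, the semiaxes are monotone under inclusion.

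Fix a small $\gamma=\gamma(\delta)$ and let $H=M^\gamma$. Given $\xi\in Z$, call $s\in\{t_0,4t_0,16t_0,\dots\}$ \emph{critical} if $\xi$ belongs to some $P(y_0,s)$ with $\rho_2\rho_3^{\gamma^2}\ge H$. Critical values do not exceed $Ch/H$. Choose the largest one, and a corresponding $y_0$. If there is none, put $s=t_0$ and $y_0=\nabla L(\xi)$.

From now on $t=4s$, and $\cK,\rho_j$ refer to $P=P(y_0,t)$. By maximality,
\begin{equation}\label{maxi}
\rho_2'(\rho_3')^{\gamma^2}\le CH\quad\text{for the parameters $\rho_j'$ of any $P(y,t')\ni\xi$ with $t'\ge t$}.
\end{equation}
In particular $c\le\rho_1\le\rho_2\le CH$ and $c\le\rho_3\le CM^{1/\gamma}$. Given a large absolute constant $C_0$, we divide $Z$ into three classes and define $\tau$ accordingly.
\begin{enumerate}[(A)]
\item There is a critical value and $\rho_2\ge C_0$. We put $\tau=c_0$.
\item There is a critical value and $\rho_2<C_0$, so that $\rho_3\ge cM^{1/\gamma}$. We put $\tau=c_0/M$.
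\item There is no critical value. We put $\tau=c_0/M$.
\end{enumerate}
In each class $t/\tau^2\le Ch/H$, and $\cK$ lies between the balls of radii $c\sqrt t$ and $C_M\sqrt t$.

\step{Step 2: a quadratic lower bound.}
Fix $\xi\in Z$, and let $m_\eta$ be the probability measure $e^{f(\eta)-|\eta-y|^2/2}m$. Since $m_\xi(Q\setminus\frac12Q)\le e^{-9h/10}$, the barycentre $\nabla L(\xi)$ of $m_\xi$ lies in $\frac23Q$. We move the origin to this point, which does not affect $e$. Then $\xi=\nabla f(\xi)$, $|\xi|\le\sqrt h$ and $|y_0|\le C\sqrt t$.

Set $\varphi(y)=-\log m_\xi(B_1(y))-\frac12|y|^2$. For $|\eta-\xi|\le C_M\sqrt t$ we have
\begin{equation}\label{tilt}
\varphi(y)+\tfrac12|y|^2=(\eta-\xi)\cdot y-L(\eta)+L(\xi)-\log m_\eta(B_1(y))+O(C_M\sqrt t).
\end{equation}
Errors of this size are negligible, because $t\ge t_0$ is large.

First choose $\eta=\xi+y$. For $|y|\le C_M\sqrt t$ we obtain
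\[
\varphi(y)\ge(\psi+q)(\xi+y)-f(\xi)-\xi\cdot y-t\ge\psi_1(y)-Ct .
\]
Here $\psi_1$ is the mollification at scale $\sqrt t$ of the middle expression. It satisfies $|\psi_1|\le C(t+|y|^2)$ and $|D^3\psi_1|\le C/\sqrt t$.

Next shrink $P$ towards $\xi$ by a fixed factor. We find $\xi_0$ with $|\xi_0-\xi|\le\sqrt h/10$ and $\xi_0+\cK_0\subset P$, where $\cK_0=c\cK$. By \eqref{fq}, $L(\xi_0)=L^+(\xi_0)$. Define
\[
\|w\|=\max_{\eta\in\cK_0}\eta\cdot w/t,\qquad\ell(y)=(\xi_0-\xi)\cdot(y-y_0).
\]
Then $|w|\le C\sqrt t\|w\|$. Letting $\eta$ vary over $\xi_0+\cK_0$ in \eqref{tilt}, we get
\[
\varphi(y)\ge\ell(y)-\tfrac12|y|^2+t\|y-y_0\|-2t .
\]
Moreover $\int e^{\eta\cdot(y-y_0)}dm_{\xi_0}\le e^t$ for $\eta\in\cK_0$. So half of the mass of $m_{\xi_0}$ lies in $\{\|y-y_0\|\le C\}$, a set covered by $Ct^{3/2}$ unit balls. By \eqref{tilt}, this set contains a point $y_1$ with $\varphi(y_1)\le Ct$.

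Let $R=C_1/\tau$, where $C_1$ is a large absolute constant, and put
\[
S(w)=\frac{\tau t}{4R}\|w\|^2,\qquad\Psi=(1-\tau)\psi_1+\tau\big(\ell-\tfrac12|y|^2\big)+S(y-y_0).
\]
On $E=\{\|y-y_0\|\le R\}$, the two lower bounds give $\varphi\ge\Psi+3S(\cdot-y_0)-Ct$. Thus $\varphi-\Psi-2S(\cdot-y_0)$ is at least $(C_1/16-C)t$ where $R/2\le\|y-y_0\|\le R$, whereas it is at most $Ct$ at $y_1$. Hence it comes within $1$ of its infimum over $E$ at a point $y_2$ with $\|y_2-y_0\|\le R/2$. In particular $\varphi(y_2)\le Ct/\tau^2$.

We claim that $D^2_x\Psi\ge-2I$, and that the sum of its two least eigenvalues is nonnegative. If $\tau=c_0/M$, this follows from Lemma~\ref{contact}, because $(1-\tau)q-\frac\tau2|y|^2$ is convex. In class (A), the $x$-Hessian of the latter function is at least $-I$, since either $M'=1$ or $\vartheta=1$. Furthermore the middle eigenvalue of $D_x^2S$ is at least $cC_0^2\ge4$. The claim follows.

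We can therefore apply \eqref{mob}, with $\lambda\le1$, to bound from below the quadratic part of $\Psi$ at $y_2$. The cubic remainder is at most $Ct\|w\|^3\le S(w)$ for $\|w\|\le c\tau^2$. For such $w$ we conclude that
\begin{equation}\label{touch}
\varphi(y_2+w)\ge\varphi(y_2)+\eta_*\cdot w+k\cdot\cC_v(x-x_0)+S(w)-1 .
\end{equation}
Here $x_0,x$ are the $x$-coordinates of $y_2,y_2+w$, and $|\eta_*|\le C_M\sqrt t$, $|k||v|\le1$.

\step{Step 3: an engulfing property.}
Let $y_3$ be the barycentre of $m_\xi$ restricted to $B_1(y_2)$. Jensen's inequality, applied to $m_\eta(B_1(y_2))\le1$, gives $e(y_3,\xi)\le-\log m_\xi(B_1(y_2))\le Ct/\tau^2$. Since $\|y_3-y_0\|\le R$, we deduce that $P\subset P(y_3,t_1)$, with $t_1=Ct/\tau^2$.

Put $\Lambda=CH^2\tau^{-3}$ in classes (A) and (B), and $\Lambda=C_M$ in class (C). We claim that
\begin{equation}\label{engulf}
P\subset P(y,3t_1)\quad\Longrightarrow\quad P(y,3t_1)-P(y,3t_1)\subset\Lambda\cK_0 .
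\end{equation}
Let $\rho_j'$ be the parameters of $P(y,12t_1)$. By \eqref{ball} and \eqref{maxi}, $\rho_1',\rho_2'\le CH$ and $\rho_3'\le CM^{1/\gamma}$. In class (B) this gives $\rho_3'\le C\rho_3$. In class (A) we have $t_1\le Ct$, hence $\rho_2'\ge c\rho_2$, and \eqref{maxi} again gives $\rho_3'\le C\rho_3$. So in all classes $|P(y,12t_1)|/|P|$ is at most of the order of $\Lambda$. This implies \eqref{engulf}, because a convex set which contains a unit ball has diameter at most $C$ times its volume.

We also have
\begin{equation}\label{margin}
\|w\|\le1/\Lambda\quad\Longrightarrow\quad P\subset P(y_3+w,3t_1).
\end{equation}
Indeed, by \eqref{engulf}, the function $\zeta\mapsto w\cdot\zeta$ oscillates by at most $t_1$ on $P(y_3,t_1)$. Let $e(y_3,\zeta_0)=0$. The concave function $w\cdot(\zeta-\zeta_0)-e(y_3,\zeta)$ vanishes at $\zeta_0$ and is nonpositive on $\partial P(y_3,t_1)$. Hence it is at most $t_1$ everywhere, and \eqref{margin} follows.

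\step{Step 4: the plates.}
Let $Q'=Q'_\xi$ have centre $x_0$, with its axis along the longest axis of $\widehat\cK$. Set
\[
\varkappa=\frac{c}{H\Lambda},\qquad r'=\varkappa\sqrt t,\qquad d'=\frac{\vartheta r'}{\max\{1,\rho_3\}},\qquad h'=c\tau^2\varkappa^2t .
\]
On $2Q'$ we have $\|y-y_2\|\le1/(2\Lambda)$, so that \eqref{touch} and \eqref{margin} apply. Also $|y|\le C\sqrt{h/H}$ there, so that $2Q'\subset Q$. Outside $\frac14Q'$ we have $S(y-y_2)\ge2h'$.

Define $\xi_*$ by $\xi_*\cdot x=(\xi+\eta_*)\cdot y$. Summing \eqref{touch} over at most $Ct^{3/2}$ unit balls, we obtain (a). Properties (b) and (c) follow from the bounds on $t$, $\rho_j$ and $\cK$ in Step 1. Finally, $J\approx\tau^4\rho_3^2MM'$.

It remains to choose $\xi$. Fix a class of outer measure at least $|Z|/3$. Select from it a maximal disjoint family of plates $2Q'_\xi$, in decreasing order of $t$. Every $\tilde\xi$ in the class has a plate which meets a selected plate $2Q'_\xi$ with $t\ge\tilde t$. Applying \eqref{margin} and \eqref{engulf} at a common point, we get $\tilde\xi\in\xi+\Lambda\cK_0$. Hence $\sum|\cK|\ge c\Lambda^{-3}|Z|$ over the selected family, and one of its members satisfies
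\[
\int_{2Q'}g\le C\Lambda^3\frac{|\cK|}{|Z|}\int_Qg .
\]
Since $|\cK|/|Q'|\le CH^2\rho_3^2\varkappa^{-3}$, Lemma~\ref{contact} yields
\[
g_{2Q'}\le C\Lambda^6H^5\tau^{-4}(\log M)\,J\,g_Q .
\]
In class (A) the factor in front of $Jg_Q$ is at most $CM^{18\gamma}$, and $J\ge cM$. In class (B) it is at most $CM^{23}$, and $J\ge cM^{2/\gamma-3}$. In both cases (I) holds, for $\gamma$ small and $M$ large. In class (C) we obtain (II).
\end{proof}

\section{Wells of bounded depth}\label{S3}

In this section and the next one, $2<p<3$, $K^{-1}I\le A\le KI$, and $u\in H^1(B_4)$ solves $\dv(A\nabla u)=0$. The constants $C$ only depend on $K$ and $p$. We fix a small parameter $\ep>0$.

A \emph{chart} is a diffeomorphism $\Xi\in C^1\cap W^{2,p}$ of a plate $Q=Q(r,d)$ into $B_4$ such that
\begin{equation}\label{chart}
|D\Xi(x)^{-1}D\Xi(y)-I|\le\ep\,(|x-y|/r)^{1-2/p}.
\end{equation}
We still write $u$ for $u\circ\Xi$. It solves $\dv(\gamma\cA\nabla u)=0$, where
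\[
\gamma\cA=|\det D\Xi|\,D\Xi^{-1}(A\circ\Xi)D\Xi^{-T},\qquad\det\cA=1 .
\]
On horizontal planes the metric $\cA^{-1}$ is proportional to $|dz+\mu\,d\bar z|^2$, with $z=x_1+ix_2$. We call $\mu$ the \emph{Beltrami coefficient} of $\cA$. Given $a\in\R^3$, $k\ne0$ and $h>0$, we set
\begin{gather*}
\theta=\frac dr,\qquad\sigma=\frac h{|k|d},\qquad dm=e^{2k\cdot x}(|\nabla u|^2+|k|^2u^2)\,dx,\\
W=|\nabla(A\circ\Xi)|+|D\Xi^{-1}D^2\Xi-D^2\cC_a| .
\end{gather*}

\begin{defin}
These data form a \emph{well of depth $h$} if
\begin{enumerate}[(W1)]
\item $m(Q)>0$ and $m(Q\setminus\frac12Q)\le e^{-h}m(Q)$;
\item $\sigma\le\ep^4$ and $r|a|\le\sigma/\ep$;
\item $r\av W\le\ep\sigma$;
\item $\av{\cA-I}+\theta^{-1}\av\mu\le\sqrt\ep\,\sigma$.
\end{enumerate}
They form a \emph{weak well} if (W1) and (W4) hold, together with $\sigma\le1$, $r|a|\le\ep$ and $r\av W\le\sqrt\ep\,\sigma$.
\end{defin}

By (W4) and \eqref{chart}, $D\Xi$ has bounded distortion, $\cA$ is uniformly elliptic, and $\gamma$ is comparable to a constant. Since $D\cC_a$ is scalar plus skew, differentiation gives
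\begin{equation}\label{grad}
|\nabla\cA|\le C(W+|a||\cA-I|),\qquad|\nabla\log\gamma|\le C(W+|a|).
\end{equation}
We denote by $b^\flat(x')$ the vertical mean of a function $b$ on a plate. Morrey's inequality in the plane, which is available because $p>2$, implies
\begin{equation}\label{M2}
\operatorname{osc}b^\flat\le Cr\av{\nabla'b},\qquad\sup|b-b^\flat|\le Cd\big(\av{\partial_3b}+r\av{\nabla'\partial_3b}\big).
\end{equation}

\begin{proposition}\label{bounded}
There is $h_0=h_0(K,p)\ge1$ such that, for every $h_1$ and for $\ep$ small depending on $K,p,h_1$, no weak well has depth in $[h_0,h_1]$.
\end{proposition}

We need a solvability lemma. Let $N=|k|$ and $\mathsf D=\nabla+k$, and let $\|\cdot\|$ be the usual norm of $L^2(Q)$.

\begin{lemma}\label{solv}
Let $Nd\ge1$ and $\|U\|=1$. There is $w\in H^2(\R^3)$ such that $\mathsf D\cdot\mathsf Dw=U$ in $Q$ and
\begin{gather}
\|w\|\le C\min\{r/N,d^2\},\quad\|\mathsf Dw\|\le C\min\{r,Nd^2\},\quad\|\mathsf D_3w\|\le Cd,\label{E1}\\
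\|bw\|\le Crd\av b,\qquad\|b\,\mathsf Dw\|\le Cr\big(\av b+d\av{\nabla b}\big)\label{E2}
\end{gather}
for every function $b$ for which the respective right-hand side is finite.
\end{lemma}

\begin{proof}
By H\"ormander \cite[Theorem~10.2.1]{Ho}, every $P(D)\neq0$ has a fundamental solution $E$ with $|\widehat{\chi E}|\le C/\sum_\beta|P^{(\beta)}|$. Here $C$ only depends on the degree and on $\chi\in C_c^\infty$. We apply this in the variables $(x'/r,x_3/d)$, with $U$ extended by zero. We get a solution satisfying
\[
|\hat w|\le C|\hat U|/\Pi,\qquad\Pi=|\zeta\cdot\zeta|+N/r+|\zeta_3|/d+d^{-2},\qquad\zeta=i\xi+k .
\]
Either $|\zeta|\le2N$ or $|\zeta|^2\le2|\zeta\cdot\zeta|$, and \eqref{E1} follows.

Let $\Delta(\xi)$ be the distance of $\xi$ from the circle $\{\zeta\cdot\zeta=0\}$. Then $|\zeta|/\Pi\le C(\Delta+1/r)^{-1}$. In a ball $\mathcal B$ of radius $1/\rho$, the set $\{\Delta\le s\}$ has measure at most $Cs^2/\rho$. As $p>2$, we obtain
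\[
\int_{\mathcal B}(|\zeta|/\Pi)^p\,d\xi\le Cr^{p-2}/\rho,\qquad\int_{\R^3}\Pi^{-p}d\xi\le Cr^{p-2}N^{1-p}\le Cr^{p-2}d^{p-1}.
\]
The inequalities of H\"older and Hausdorff--Young give $\|bw\|\le C\|b\|_{L^p}\|1/\Pi\|_{L^p}$. This is the first bound in \eqref{E2}.

For the second one, extend $b$ by reflection to a $d$-neighbourhood of $Q$ and cut it off. Split it into Littlewood--Paley pieces $b_\rho$, $\rho=d,d/2,\dots$, with spectrum in $B_{2/\rho}$ and
\[
\|b_\rho\|_{L^p}\le C(\rho/d)(r^2d)^{1/p}\big(\av b+d\av{\nabla b}\big).
\]
Now split $\hat w$ over cubes of side $1/\rho$. Almost orthogonality and the preceding argument give $\|b_\rho\mathsf Dw\|\le C(r^{p-2}/\rho)^{1/p}\|b_\rho\|_{L^p}$. Summing over $\rho$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
Consider a weak well with $m(Q)=1$, and let $\lambda=\sqrt\ep\,\sigma$. Note that $Nd\ge1$ and $\lambda d=\sqrt\ep\,h/N$. By \eqref{grad} and \eqref{M2},
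\[
r\av{\nabla\cA}\le C\lambda,\qquad\av{\cA-\cA^\flat}\le C\lambda\theta,\qquad|\cA^\flat-I|\le C\lambda .
\]
The Schur complement of $\cA^\flat_{33}$ is the inverse of the horizontal block of $(\cA^\flat)^{-1}$. Write it as $sI+S_0$, with $S_0$ trace free. By (W4), $\av{S_0}\le C\lambda\theta$. Therefore $\cA/s=I+E+F$, where $E=(\cA-\cA^\flat+S_0)/s$, the matrix $F$ only depends on $x'$, and
\[
\av E+d\av{\nabla E}\le C\lambda\theta,\qquad|F|+r\av{\nabla F}\le C\lambda,\qquad|F_{ij}|\le C\lambda^2\quad(i,j\le2).
\]

Let $\chi$ be a cut-off adapted to $Q$, equal to $1$ on $\frac12Q$, and let $U=e^{k\cdot x}\chi u$. Let $w$ be the real solution associated with $U/\|U\|$ by Lemma~\ref{solv}, and put $Z=\chi e^{k\cdot x}w$. Testing the equation with $Z/(\gamma s)$, we obtain
\[
-\int\nabla u\cdot\nabla Z=\int(E+F)\nabla u\cdot\nabla Z-\int Zs^{-1}\cA\nabla u\cdot\nabla\log(\gamma s).
\]
The left-hand side equals $\|U\|+\int e^{k\cdot x}u(2\nabla\chi\cdot\mathsf Dw+w\Delta\chi)$. By \eqref{E1} and (W1), this is $\|U\|+O(e^{-h/2}/N)$.

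On the right we use $\|e^{k\cdot x}\nabla u\|\le1$. By \eqref{E2}, the term containing $E$ is $O(\lambda d)$. By \eqref{grad}, \eqref{E1} and \eqref{E2}, the last integral is $O(\lambda d+\ep/N)$. The horizontal block of $F$ contributes $O(\lambda^2Nd^2)$, and the terms of $F$ containing $\partial_3Z$ contribute $O(\lambda d)$. Finally, for $j\le2$,
\[
\int F_{3j}\,\partial_3u\,\partial_jZ=\int F_{3j}\,\partial_ju\,\partial_3Z-\int Z\,\partial_jF_{3j}\,\partial_3u=O(\lambda d).
\]
Altogether, $N\|U\|\le C(e^{-h/2}+\sqrt\ep\,h+\ep h^2)$.

On the other hand, testing the equation with $\chi^2e^{2k\cdot x}u$ gives $m(\frac12Q)\le CN\|U\|$. This contradicts (W1) if $h_0$ is large and $\ep$ is small.
\end{proof}

\section{The descent}\label{S4}

\begin{proposition}\label{nowell}
For every sufficiently small $\ep$ there is $\ep_0=\ep_0(K,p,\ep)>0$ such that, if
\begin{equation}\label{mor0}
\int_{B_r(x)\cap B_4}|\nabla A|^p\le\ep_0^p\,r^{3-p}\qquad\text{for all }x\text{ and }r,
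\end{equation}
then no well has depth $h\ge h_0$.
\end{proposition}

\begin{proof}
Fix $\delta$ with $1+\delta<p/2$. We shall choose, in this order, $M$ large, $\theta_M$ small, $t_0$ and $h_1$ large, and finally $\ep$ and $\ep_0$ small. The constants $C_M$ below may depend on $\theta_M$, but not on the later parameters.

Consider a well of depth $h>h_1$. By a dilation we may assume that $r=1$. We shall construct either a weak well of depth in $[h_0,h_1]$, or a well of depth in $[h_0,h/2]$. After finitely many repetitions, this contradicts Proposition~\ref{bounded}.

\step{Step 1: the corrector.}
If $\theta\ge\theta_M$, put $\phi=e=0$. Otherwise we work in the variables $y=(x',x_3/\theta)$ and extend $\mu$ to a torus. To do so, we subtract its mean, apply a Sobolev extension in $y'$ and an even reflection in $y_3$, and add the mean back. By \eqref{grad}, the $L^p$ norms of $\mu$, $\nabla_y\mu$ and $\partial_{y_3}\mu$ are at most $C\sqrt\ep\sigma\theta$, $C\ep\sigma$ and $C\ep\sigma\theta$, respectively. Let $\mu_0$ be the mean over the torus, and set
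\[
\phi=\mu_0\bar z+4\partial_z\Delta_y^{-1}(\mu-\mu_0),\qquad e=\phi_{\bar z}-\mu=-\partial_{y_3}^2\Delta_y^{-1}(\mu-\mu_0).
\]
In the variables $x$, the Calder\'on--Zygmund inequality gives
\begin{align}
\big\langle\theta^{-1}|\nabla'\phi|+|\partial_3\phi|+|\cA-I|+\theta^{-1}|\mu|\big\rangle_Q&\le C\sqrt\ep\,\sigma,\label{G1}\\
\big\langle|\nabla\nabla'\phi|+\theta|\partial_3^2\phi|+\theta^{-1}|\nabla'e|+|\partial_3e|+W+|\nabla\cA|\big\rangle_Q&\le C\ep\sigma.\label{G2}
\end{align}
Let $G$ be the function in \eqref{G2} plus $\sqrt\ep$ times the function in \eqref{G1}. We regard $\phi$ also as a horizontal vector field. By \eqref{M2}, $|k\cdot\phi|\le C\sqrt\ep\,h$.

\step{Step 2: the selection.}
Apply Proposition~\ref{sel} to the measure $e^{2k\cdot\phi}m$, with depth $h/2$, vector $2k$ and $g=G^p$. Put $\sigma'=h'/(|k|d')$, so that $\sqrt J=2\sigma'/(r'\sigma)$. Unless otherwise stated, averages are now taken over $2Q'$. We obtain
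\begin{equation}\label{gain}
r'\av G\le\varkappa:=\Gamma\ep\sigma',\qquad r'\sigma\le\Gamma\sigma',\qquad\av G\le C_M\ep\sigma,\qquad\sigma'\le C_M\sigma .
\end{equation}
In alternative (I), $\Gamma=CM^{(1+\delta)/p-1/2}$, which is as small as we please. In alternative (II), $\Gamma=C_M$.

\step{Step 3: the new coordinates.}
Write $x=x_0+\mathcal O\tilde x$, where the rotation $\mathcal O$ takes the vertical direction to the axis of $Q'$, and $|\mathcal O-I|\le C_M\theta$. Tildes refer to these coordinates. We choose $\theta_M$ so small that $|\mathcal O-I|^2\le\theta$ whenever $\theta<\theta_M$. Then
\[
|\tilde\nabla'^2\phi|\le CG,\qquad|\tilde\nabla'\tilde\nabla\phi|+\theta|\tilde\partial_3^2\phi|+\theta^{-1}|\tilde\nabla'e|+|\tilde\partial_3e|\le C_MG .
\]
It is important that the first constant does not depend on $M$.

Let $\phi_0(\tilde x')$ be the vertical mean of $\phi$ over $2Q'$, minus the affine function for which $\phi_0$ and $\nabla\phi_0$ have mean zero. Then $r'\av{D^2\phi_0}\le C\varkappa$. Hence $|\nabla\phi_0|\le C\varkappa$, and the same bound holds for the scaled H\"older seminorm of $\nabla\phi_0$ of exponent $1-2/p$. By Poincar\'e's inequality and \eqref{M2},
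\begin{equation}\label{phi0}
\sup|\phi-\phi_0-\ell|\le C_M\theta r'\varkappa,\qquad\av{\tilde\nabla'(\phi-\phi_0-\ell)}\le C_M\theta\varkappa,
\end{equation}
where $\ell$ is affine, $|\tilde\nabla'\ell|\le C_M\theta\sigma$ and $|\tilde\partial_3\ell|\le C_M\sigma$.

Let $\tilde\mu$ be the Beltrami coefficient in the coordinates $\tilde x$, and let now $z=\tilde x_1+i\tilde x_2$. We claim that, for a constant $\beta$ with $|\beta|\le C_M\theta\sigma$,
\begin{equation}\label{belt}
\av{\tilde\mu}\le C_M\theta\sigma,\qquad\av{\tilde\mu-\partial_{\bar z}\phi_0-\beta}\le C_M\theta\varkappa .
\end{equation}
For $\theta\ge\theta_M$ this follows from \eqref{gain} and Poincar\'e's inequality. Let $\theta<\theta_M$. Then $\tilde\mu-\mu$ is a function of $\cA$ which vanishes at $I$ and has Lipschitz constant $C_M\theta$. The rotation changes $\phi_{\bar z}$ by a linear function of $\nabla\phi$ with coefficients $O(C_M\theta)$. The mean oscillations of $\cA$ and $\nabla\phi$ are at most $C_M\varkappa$, and that of $e$ is at most $C_M\theta\varkappa$. Together with \eqref{phi0}, this proves \eqref{belt}.

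In the horizontal coordinate $w=z+\beta\bar z+\phi_0$, the Beltrami coefficient becomes
\[
\frac{\tilde\mu w_z-w_{\bar z}}{\overline{w_z}-\tilde\mu\,\overline{w_{\bar z}}}.
\]
By \eqref{belt}, its $L^p$ average is at most $C_M\theta\varkappa$. It is unchanged in the coordinates $X=(w+b\tilde x_3,\lambda\tilde x_3)$. We choose the constants $b$ and $\lambda$, with $|b|+|\lambda-1|\le C_M\sigma$, so as to normalize the third column of the mean metric. The matrix $\cA_X$ in these coordinates then satisfies $\av{\cA_X-I}\le C_M\varkappa$.

Finally define $Y$ by $X=Y-\cC_{\tilde v}(Y)$, where $\tilde v=\mathcal O^{-1}v$. We have $r'|v|\le C_M\sigma'\theta'$. So $D_YX$ is within $C_M\sigma'\theta'$ of $I$, and within $C_M(\sigma'\theta')^2$ of a conformal matrix. The map $T:Y\mapsto x$ differs from $x_0+\mathcal OY$ by at most $C_M\sigma r'$ along the plane of $Q'$, and by at most $C_M\sigma d'$ along its axis. In particular it is defined on $\frac32Q''$, where $Q''=Q(r',d')$.

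Put $\Xi'=\Xi\circ T$ and $a'=\mathcal O^{-1}(a-v)$. Condition \eqref{chart} holds for $\Xi'$, since $C\ep r'^{1-2/p}+C_M\sigma\le\ep$. By the chain rule,
\[
W'\le CW\circ T+C|D^2\phi_0|+C_M\sigma(|a|+|v|).
\]
Using \eqref{gain} and (W2), we obtain on $\frac32Q''$
\begin{equation}\label{new}
\begin{gathered}
r'|a'|\le\Gamma\sigma'/\ep+C_M\sigma',\qquad r'\av{W'}\le C\Gamma\ep\sigma',\\
\av{\cA'-I}+\theta'^{-1}\av{\mu'}\le C_M\ep\sigma' .
\end{gathered}
\end{equation}

\step{Step 4: the new weight.}
The total exponential weight of the measure $m'$ in Proposition~\ref{sel}(a) is $e^{2\Phi}$, where
\[
\Phi=(k+\tfrac12\xi_*)\cdot x+k\cdot\phi+k\cdot\cC_v(x-x_0).
\]
Write $X=\mathsf L\tilde x+\phi_0$, with $\mathsf L$ linear. Define $k'$ by requiring that $k'\cdot\mathsf L\tilde x$ be the linear part of $(k+\frac12\xi_*)\cdot x+k\cdot\ell$. Then $|k'-\mathcal O^{-1}k|\le C_M\sigma|k|$. Moreover, by Proposition~\ref{sel}(c) and the bounds on $\tilde\nabla'\ell$ and $\beta$, the first two components of $k'$ and of $k$ differ by at most $C_M\theta|k|$.

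Hence replacing $k\cdot(\phi-\ell)$ by $k'\cdot\phi_0$ costs at most $C_M|k|\theta r'\varkappa\le C_M\ep h'$. Replacing $k\cdot\cC_v(x-x_0)$ by $k'\cdot\cC_{\tilde v}(Y)$ costs at most $C_M\sigma h'$. Consequently
\[
\Phi=\text{const}+k'\cdot Y+O(C_M\ep h').
\]
Since $h'\ge t_0/C_M$ is large, (W1) holds on $Q''$ for $\Xi'$, $k'$ and any depth $h''\le h'/2$.

\step{Step 5: conclusion.}
In alternative (II), \eqref{new} shows that we have a weak well of depth $h'/2\in[h_0,t_0]$.

In alternative (I), take $h''=\min\{h'/2,\ep^4|k'|d'\}$. Then $h_0\le h'/C_M\le h''\le h/2$. If $\theta\le M^{-1/2}$, Proposition~\ref{sel}(b) gives $\sigma'\le C\sigma$, and so $h''\ge h'/C$. In this case, and also when $h''=h'/2$, the estimates \eqref{new} imply (W2)--(W4), provided that $M$ is large.

There remains the case in which $\theta>M^{-1/2}$ and $h''=\ep^4|k'|d'$. This is the only place where we use \eqref{mor0}. We have $\theta'\ge1/C_M$, and
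\[
r'|a'|\le r'\ep^3+C_M\ep^4\le\ep^3,\qquad r'\av{W'}+\av{\cA'-I}\le C_M\ep^5 .
\]
Let $\mathsf B$ be the mean of $D\Xi'$. By Poincar\'e's inequality, $\av{\mathsf B^{-1}D\Xi'-I}\le C\ep^3$. Therefore $r'\av{\mathsf B^{-1}D^2\Xi'-D^2\cC_{a'}}\le C_M\ep^5$. Define
\[
\Xi''(Y)=\Xi'(0)+\mathsf B\big(Y+\cC_{a'}(Y)\big).
\]
As $W^{2,p}\subset L^\infty$, we obtain on $\frac32Q''$
\[
\sup|\mathsf B^{-1}(\Xi'-\Xi'')|+r'\av{\mathsf B^{-1}D(\Xi'-\Xi'')}\le C_M\ep^5r' .
\]
Thus $\Xi''$ is a chart on $Q''$. Passing from $\Xi'$ to $\Xi''$ changes $k'\cdot Y$ by at most $C_M\ep h''$, so (W1) and (W2) still hold. By \eqref{mor0} and Poincar\'e's inequality,
\[
r'\av{W''}\le C_M\ep_0+C\ep^6,\qquad\av{\cA''-I}\le C_M(\ep_0+\ep^5).
\]
Choosing $\ep_0\le\ep^6$, we get (W3) and (W4) as well.
\end{proof}

\section{Proofs of the three-spheres inequality and of the stability results}\label{S5}

\begin{lemma}\label{basic}
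Let $A$ and $u$ be as in Section~\ref{S3}. If \eqref{mor0} holds and $\av{A-I}_{B_4}\le\ep_0$, with $\ep_0=\ep_0(K,p)$ small, then
\[
\|u\|_{H^1(B_2)}\le C\|u\|_{H^1(B_1)}^\alpha\|u\|_{H^1(B_4)}^{1-\alpha},
\]
where $C$ and $\alpha\in(0,1)$ only depend on $K$ and $p$.
\end{lemma}

\begin{proof}
For large $N$, consider the measure $d\nu=e^{2N/|x|}(|\nabla u|^2+N^2u^2)dx$ on $D=B_4\setminus B_{1/2}$. Let $\frac34\le|x_0|\le3$, and put
\[
\Xi(Y)=x_0+Y+\cC_a(Y),\qquad a=-\frac{3x_0}{4|x_0|^2},\qquad k_0=-\frac{x_0}{|x_0|^3}.
\]
Taylor's formula gives
\begin{equation}\label{taylor}
\frac1{|\Xi(Y)|}=\frac1{|x_0|}+k_0\cdot Y+\frac{|Y|^2}{4|x_0|^3}+O(|Y|^3).
\end{equation}
Take $r=d=\ep^5$, $k=Nk_0$ and $h=Nr^2/800$, so that $\sigma\approx r$. Then $r\av W+\av{\cA-I}\le Cr^2+Cr^{-3/p}\ep_0$. Hence (W2)--(W4) hold if $\ep$, and then $\ep_0$, are small.

By Proposition~\ref{nowell}, $m(Q)\le e^hm(Q\setminus\frac12Q)$ for large $N$. By \eqref{taylor},
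\[
ce^{-h/2}\nu(B_{cr}(x_0))\le e^{2N/|x_0|}m(Q)\le Ce^{-h}\nu(D).
\]
Cover the shell $\{\frac34\le|x|\le3\}$ by finitely many such balls. For $N\ge N_0(K,p)$, it carries at most half of $\nu(D)$. Hence
\[
e^N\|u\|^2_{H^1(B_2\setminus B_1)}\le N^2\big(e^{4N}\|u\|^2_{H^1(B_1)}+e^{2N/3}\|u\|^2_{H^1(B_4)}\big).
\]
The lemma follows by optimizing over $N\ge N_0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}]
Condition \eqref{morrey} persists when $p$ is decreased. So we may take $p$ as close to $2$ as we need.

First let $c$, $f$ and $F$ vanish. Make the linear change of variables which takes the mean of $A$ over $B_r$ to $I$. By Poincar\'e's inequality, if $\ep_*$ is small, Lemma~\ref{basic} applies at a prescribed number, depending on $K$, of dyadic scales around $r$. Iterating it and using Caccioppoli's inequality, we find $\Lambda=\Lambda(K)>3$ such that, with $\eta=0$,
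\begin{equation}\label{3s}
\|u\|_{L^2(B_{3r})}\le C\big(\|u\|_{L^2(B_r)}+\eta\big)^\alpha\big(\|u\|_{L^2(B_{\Lambda r})}+\eta\big)^{1-\alpha}
\end{equation}
for $r\le r_*/C$.

Next we include $c$. In a ball of radius $R_0=\rho_0/C(K,\kappa)$, the equation $\dv(A\nabla w)+cw=0$ has a solution with $\frac12\le w\le2$. This is the part of \cite[Lemma~4.2]{ARRV} which only uses \eqref{ell}. The H\"older estimate of De Giorgi and Nash, Caccioppoli's inequality and Meyers' estimate \cite{Me} give $r\av{\nabla w}_{B_r}\le C(r/R_0)^\beta$, with $\beta>0$. This holds for balls in the concentric ball of radius $R_0/2$, provided that $p$ is close to $2$. Hence $w^2A$ satisfies \eqref{morrey} there with $5\ep_*$ and a controlled smaller $r_*$. Since $\dv(w^2A\nabla(u/w))=0$, inequality \eqref{3s} holds again for small $r$.

To include $f$ and $F$, subtract from $u$ the solution of the inhomogeneous equation with zero Dirichlet data on $\partial B_{\Lambda r}$. Its $L^2$ norm is at most $C\eta$. Thus \eqref{3s} holds in general, for $r/\rho_0$ smaller than a constant depending on $K,p,\kappa,\rho_0/r_*$.

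In \cite[Sections~5 and 6]{ARRV}, the Lipschitz condition enters only through an inequality of this form. The chain of balls in \cite[Theorem~5.1]{ARRV} is now taken with radii $h/(2\Lambda)$, $3h/(2\Lambda)$ and $h/2$. It has length at most $C|\Omega|/h^3$ and yields propagation of smallness in the interior. For concentric balls, this is Theorem~\ref{T3}. The global propagation estimate \cite[Theorem~5.3]{ARRV} follows by applying Theorem~\ref{T3} along interior cones. Finally, the extension theorem \cite[Theorem~6.2]{ARRV} only requires \eqref{ell}. It continues $u$ across $\Sigma$ as a solution whose right-hand side, and whose norm on a fixed exterior ball, are bounded by $C\eta$. The two propagation estimates, applied to this extension, give Theorems~\ref{T1} and \ref{T2}.
\end{proof}

\section{Sharpness of the exponent}\label{S6}

As in the examples of Pli\'s \cite{Pl} and Miller \cite{Mi}, we alternate modes of increasing frequency. Here consecutive modes are nearly parallel, and we keep them only on a thin set. Elsewhere they are replaced by two-dimensional solutions. On the thin set, which has relative measure $\delta$, the gradient of $A$ has size $\delta^{-1/2}$, up to logarithmic factors.

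\begin{proof}[Proof of Theorem \ref{T4}]
\step{Step 1: the geometry.}
We use coordinates $(t,s,x)$, and put $u=c=0$ and $A=I$ for $t\ge0$. For small negative $t$, let
\[
\Theta=\exp\exp(-1/t),\qquad G=\Theta^3,\qquad\mathcal L=\Theta'/\Theta=\log\Theta\,(\log\log\Theta)^2 .
\]
Divide this region into consecutive layers $t_0\le t\le t_0+\delta/\mathcal L(t_0)$, where $\delta=\Theta(t_0)^{-1/10}$. Near each layer we translate $t_0$ to $0$ and multiply lengths by $\mathcal L(t_0)$. In these local units $G=\nu g$, where $\nu=\delta^{-30}$, and $g$ is holomorphic and close to $e^{3t}$ in the unit disc. Put $g_2=g''(0)/2$.

Tile the layer by translates in $s$ of the rectangle $0<t<\delta$, $|s|<\delta^7$. In each rectangle take cut-offs $\eta_1,\dots,\eta_4$ such that $\eta_l$ is supported in
\[
R_l=\{l\delta^2<t<\delta-l\delta^2,\ |s|<\delta^7-l\delta^8\},
\]
equals $1$ on $R_{l+1}$, and satisfies $|\partial_t^a\partial_s^b\eta_l|\le C_{ab}\delta^{-2a-8b}$. With a large constant $C_1$, define in each rectangle
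\[
\beta=\nu\eta_2\big(g_2(\delta^{14}-s^2)+3C_1\delta^{15}\big).
\]

\step{Step 2: the modes and the matrix.}
For large integers $j$, let $\Theta(t_j)=j$, $k_j=G'(t_j)$ and $\theta_j=(-1)^jj^{-1/20}$. Define
\[
\Phi_j=-G-j(\Theta-j)^2-\beta+i\theta_j\big(k_js-(t-t_j)\partial_s\beta\big)+ik_j\sqrt{1-\theta_j^2}\;x,
\]
and $\zeta_j=\nabla\Phi_j/k_j$. In this step, $O(\delta^a)$ denotes a function whose derivatives of each order $l$, in local units, are bounded by $C_l\delta^{a-10l}$.

Where $|\Theta-j|\le2$, we have $t-t_j=O(\delta^{10})$ and $\theta_j^2\approx\delta$. The function $b=\beta/k_j$ satisfies
\[
b_t=O(\delta^{12}),\qquad b_s=O(\delta^7),\qquad b_{ts}=O(\delta^5),\qquad b_{ss}=O(\delta^{-1}).
\]
Therefore
\[
\zeta_j=\Big(-1+O(\delta^{10})-i\theta_j\big(b_s+O(\delta^{15})\big),\ -b_s+i\theta_j\big(1+O(\delta^9)\big),\ i\sqrt{1-\theta_j^2}\Big),
\]
with real error terms. Consider the residual
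\[
\mathcal E_j(A)=k_j^{-2}e^{-\Phi_j}\dv(A\nabla e^{\Phi_j})=A\zeta_j\cdot\zeta_j+k_j^{-1}\dv(A\zeta_j).
\]
We obtain $\operatorname{Re}\mathcal E_j(I)=O(\delta^{10})$ and $\operatorname{Im}\mathcal E_j(I)=O(\delta^{31/2})$.

We seek $A=I+B(t,s)$, with free entries $B_{xx},B_{xs},B_{xt},B_{ts}$, and with $B_{tt}=0$ and $B_{ss}=B_{ts}^2$. The $(t,s)$ block of $A$ then has determinant one. Take a smooth $\omega\ge0$, supported in $(-1.2,1.2)$, with $\sum_l\omega(\cdot-2l)=1$. Consider the two complex equations
\[
\sum_{j\text{ even}}\omega(\Theta-j)\mathcal E_j(A)=0,\qquad\sum_{j\text{ odd}}\omega(\Theta-j)\mathcal E_j(A)=0 .
\]
The leading part of $\mathcal E_j(I+B)-\mathcal E_j(I)$ is
\[
-(1-\theta_j^2)B_{xx}-2\theta_j\sqrt{1-\theta_j^2}\,B_{xs}-2i\Big(\sqrt{1-\theta_j^2}\,B_{xt}+\theta_jB_{ts}\Big).
\]
When the free entries change by $O(\delta^a)$, the other terms change by $O(\delta^{a+7})$. Since the signs of $\theta_j$ alternate, the leading parts form two decoupled real $2\times2$ systems, with inverses $O(\delta^{-1/2})$.

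Solve these systems repeatedly, each time for the current residual. The first correction has $B_{xx},B_{xs}=O(\delta^{19/2})$ and $B_{xt},B_{ts}=O(\delta^{15})$. The later ones are $O(\delta^{16})$. For any given $n$, finitely many corrections give
\[
B=O(\delta^{19/2}),\qquad B_{ts}=O(\delta^{15}),\qquad\mathcal E_j(I+B)=O(\delta^{10n})\ \text{ where }|\Theta-j|\le0.8 .
\]
Let $A_0$ be the matrix obtained on multiplying the four free entries by $1-\eta_4$.

\step{Step 3: an approximate solution.}
Near a rectangle, the $(t,s)$ block of $A_0$ has an isothermal coordinate $w$ with
\[
|\nabla(w-t-is)|\le\delta^{29/2},\qquad|w-t-is|\le C\delta^{31/2}.
\]
Indeed, cut off its Beltrami coefficient at scale $\delta$. The scaled $C^{1/20}$ norm is at most $C\delta^{15-9/20}$, so the Beltrami equation is solved by a Neumann series. By interior estimates, the higher derivatives of $w$ are bounded by powers of $1/\delta$. For complex constants $\alpha,\alpha'$, the function
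\[
v=\operatorname{Re}\big((\alpha+\alpha'w)e^{-H}\big),\qquad H=\nu\big(g(w)+g_2\delta^{14}+C_1\delta^{15}\big),
\]
solves $\dv(A_0\nabla v)=0$. If $C_1$ is large, Taylor's formula gives, in the rectangle,
\begin{equation}\label{dom}
\tfrac12C_1\nu\delta^{15}\le\operatorname{Re}H-G-\nu g_2(\delta^{14}-s^2)\le2C_1\nu\delta^{15},\qquad\nu\delta^{15}\approx\Theta^{3/2}.
\end{equation}

Let $\chi$ equal $1$ on $[-0.7,0.7]$ and be supported in $(-0.8,0.8)$. In each rectangle we set
\[
u=(1-\eta_3)\sum_j\chi(\Theta-j)\operatorname{Re}(\alpha_je^{\Phi_j})+\eta_1v .
\]
At each point at most three terms are present. Let $\mathsf m$ be the largest of their amplitudes $|e^{\Phi_j}|$, $|e^{-H}|$.

Wherever a cut-off of a term varies, the amplitude of that term is at most $e^{-\Theta/4}\mathsf m$. For $\chi$, this follows by comparison with the adjacent mode. For $\eta_1$ and $\eta_3$ it follows from \eqref{dom}, since $\eta_2=0$ in the first case and $\eta_2=1$ in the second. Hence, in the original units, $f=\dv(A_0\nabla u)$ satisfies
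\begin{equation}\label{err}
|f|+|\nabla f|\le\Theta^{C-n}\mathsf m,\qquad|u|+|\nabla u|+|D^2u|\le\Theta^C\mathsf m
\end{equation}
for $|t|$ small, with $C$ independent of $n$.

\step{Step 4: a lower bound.}
Choose the $\alpha_j$, and the pairs $\alpha,\alpha'$ of the various rectangles, independently and uniformly in the annulus $\{1\le|\alpha|\le2\}$. Fix a point. If one amplitude exceeds the others by a suitable factor $\Theta^C$, then $|u|+|\nabla u|\ge\mathsf m/C$, because the dominant term oscillates rapidly.

Otherwise two terms have amplitude at least $\Theta^{-C}\mathsf m$, and their cut-offs equal $1$. The real linear map from their coefficients to $(u,\nabla u)/\mathsf m\in\R^4$ then has a right inverse of norm at most $\Theta^C$. Indeed, for $v$ and a mode, $\alpha,\alpha'$ control $(u,u_t,u_s)$, and $\alpha_j$ controls $u_x$. For two modes, the range is spanned by $(1,\operatorname{Re}\nabla\Phi_l)$ and $(0,\operatorname{Im}\nabla\Phi_l)$, $l=j,j+1$. The real parts differ by $2\Theta'(2j+1-\Theta)$ in the $t$ direction. The $(s,x)$ components of the imaginary parts form an angle comparable to $|\theta_j|$.

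Consequently, for large $n_1$, the probability that $|u|+|\nabla u|\le\Theta^{-n_1}\mathsf m$ at the given point is at most $\Theta^{C-4n_1}$. By \eqref{err}, in the region $j\le\Theta\le j+1$, $|s|,|x|\le1$, it suffices to test a net of $j^{3n_1+C}$ points. The sum of these probabilities over all large $j$ is less than one if $n_1$ is large, and $n_1$ can be chosen independently of $n$. Thus we may fix the coefficients so that
\begin{equation}\label{low}
|u|+|\nabla u|\ge\Theta^{-n_1-1}\mathsf m\qquad\text{for small }t<0\text{ and }|s|,|x|\le1 .
\end{equation}

\step{Step 5: the exact equation.}
Put $\varrho=f/(u^2+|\nabla u|^2)$, and
\[
A=A_0-\varrho u\,I,\qquad c=\dv(\varrho\nabla u)-\varrho u .
\]
A direct computation gives $\dv(A\nabla u)+cu=0$. If $n$ is large, \eqref{err} and \eqref{low} give $|\varrho u|+|\nabla(\varrho u)|+|c|\le\Theta^{-1}$. As $t\to0^-$, we have $A\to I$, and $u$ tends to zero with all its derivatives. So the equation holds across $t=0$.

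In each layer $|\nabla A|\le C$, except on a fraction $C\delta$ of each rectangle, where $|\nabla A|\le C\mathcal L\delta^{-1/2}$. Consider a ball of radius $r$, and let $p<2$. The layers of thickness at most $r$ contribute to $\int|\nabla A|^p$ at most
\[
Cr^3\big(1+\sup\mathcal L^p\delta^{1-p/2}\big)\le C_pr^3 .
\]
In the thicker layers $\delta\ge r$, so that $|\nabla A|\le Cr^{-2/3}$. Thus $r\av{\nabla A}_{B_r}\le C_pr^{1/3}$. It remains to restrict to a small ball $B_R$ centred at the origin, and to cut off $A-I$ and $c$ outside it.
\end{proof}

\end{document}
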